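\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}

\title{\large\bf SMALL FACES OF HIGH-DIMENSIONAL POLYTOPES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Every convex polytope of sufficiently high dimension has a $k$-dimensional
face with at most $6^k$ vertices, and one with fewer than $25k$ facets. The
cube shows that both bounds are optimal except for the constants $6$ and
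$25$. Dimension $O(k^2\log^8k)$ suffices, and the polytope is not assumed to
be simple or rational. The main step is an entropy argument which shows
that, up to a controlled factor, the complete flags of a polytope are
counted by chains with very few members. This is combined with an inequality
between consecutive face numbers and with the upper bound theorem.
\end{abstract}

\section*{Introduction}

Every three-dimensional convex polytope has a face which is a triangle, a
quadrilateral or a pentagon. In dimension five or more there is always a
triangle or a quadrilateral, by a theorem of Kalai [9]. For any $k\ge 2$,
let $v(k)$ be the least number such that every polytope of sufficiently high
dimension has a $k$-face with at most $v(k)$ vertices, with $v(k)=\infty$ if
there is no such number. Define $n(k)$ in the same way, with facets in place
of vertices. Since the faces of a cube are cubes,
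$$ v(k)\ \ge\ 2^k \qquad\hbox{and}\qquad n(k)\ \ge\ 2k . $$
Kalai's cube--simplex conjecture [9] predicts that every polytope of high
dimension has a $k$-face which is a simplex or a combinatorial cube. This
would give equality in both places. The finiteness of $v(k)$ is a weaker
form of the conjecture (see [9], [11]).

For simple polytopes these questions are well understood. Nikulin's
inequality [12] bounds the average size of a $k$-face, and Kalai deduced
from it that a simple polytope of dimension at least $2k^2$ has a $k$-face
with at most $2k$ facets. De Loera, Fang, Guo, Lu and Zheng [7] recently
proved the cube--simplex conjecture for simple polytopes. These arguments
use the fact that all faces of a given dimension lie in the same number of
larger faces.

For general polytopes the known bounds come from linear programming on flag
numbers, for one value of $k$ at a time. Meisinger, Kleinschmidt and Kalai
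[11] showed that a rational polytope of dimension at least $9$ has a
$3$-face with fewer than $78$ vertices or fewer than $78$ facets. It is
shown in [7] that every polytope of dimension at least $15$ has a $3$-face
with at most $13$ facets. We know of no published bound for $k\ge4$.

We determine the order of growth of $\log v(k)$ and of $n(k)$. A \emph{flag}
is a maximal chain of faces; the $k$-cube has $2^k\,k!$ flags. Throughout,
$\log$ is the logarithm to base $2$.

\begin{maintheorem}
There is an absolute constant $C$ such that, for all $k\ge2$, every convex
polytope of dimension at least $Ck^2(\log k)^8$ has
\begin{itemize}
\item[\rm(a)] a $k$-face with at most $6^k\,k!$ flags and at most $6^k$ vertices;
\item[\rm(b)] a $k$-face with fewer than $25k$ facets and fewer than $12^k$ vertices.
\end{itemize}
\end{maintheorem}

Thus $v(k)$ is exponential in $k$ and $n(k)$ is linear in $k$, as the
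cube--simplex conjecture predicts. We do not obtain the predicted constants,
and we do not settle that conjecture itself.

The proof passes to a smaller face three times. Intersection cohomology
gives an inequality between consecutive face numbers (Proposition 1.1). It
shows that a polytope has a large face with few flags whenever some set of
short chains is nearly as numerous as the set of all flags. A first, crude
application gives faces whose number of flags is at most exponential in the
fifth power of their dimension (Corollary 1.3).

The main step shows that such sets of short chains exist. A polytope with
$\varphi$ flags has enough chains of length $O(\log\log\varphi)$ (Theorem
2.1). To find them we maximize a weighted entropy over all probability
distributions on flags, and we show that near the maximum the flag is cut
into simplices. In Section 3 the upper bound theorem for flags is turned
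into a monotonicity property of the smallest faces (Proposition 3.2). This
removes the remaining logarithmic factors and gives the constants in the
theorem. For polytopes with at most exponentially many vertices, a dimension
which is nearly linear in $k$ suffices (Corollary 3.4).

\section{Consecutive face numbers}

The faces of a polytope $P$ include $\emptyset$ and $P$. The \emph{rank} of
a face $F$ is $\rk F=\dim F+1$. The smallest face containing $F$ and $G$ is
denoted $F\vee G$. If $G\subset F$, the faces between $G$ and $F$ form the
face lattice of a polytope $F/G$ of rank $\rk F-\rk G$. All polytopes of
rank at most $2$, including the empty one, are regarded as simplices.

Let $P$ have rank $r$, and let $\varphi(P)$ be its number of flags. Then
$\varphi(P)\ge r!$, with equality for the simplex, and
$\varphi(F)\le\varphi(P)$ for each face $F$. A \emph{composition} of $r$
with $m$ parts is a sequence $\alpha=(\alpha_1,\dots,\alpha_m)$ of
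nonnegative integers with sum $r$. We write $f_\alpha(P)$ for the number of
chains of faces
\begin{equation}
\emptyset=G_0\subseteq G_1\subseteq\cdots\subseteq G_m=P
\qquad\hbox{with}\quad \rk(G_i/G_{i-1})=\alpha_i .
\end{equation}
These are the flag numbers of $P$. The following inequality allows one
member of such a chain to be moved up by one rank. Inequalities comparing
each face number with the number of vertices or of facets were proved by
Hinman [8].

\begin{proposition}
Let $P$ be a polytope of rank $r$, and let $N_p$ be the number of its faces
of rank $p$. Then $N_p\le(p+1)\,N_{p+1}$ for $1\le p\le r/2$.
\end{proposition}

The proof uses the combinatorial intersection cohomology sheaf of [1] and
[6], for which we follow the account in [5, \S2]. Let $\sigma\subset\R^r$ be
the cone over the polar of $P$. It has $N_p$ faces of codimension $p$. Let
$A$ be the ring of polynomial functions on $\R^r$, with linear forms in
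degree one. For a face $\tau$ of $\sigma$, let $A_\tau$ be the quotient ring
of polynomial functions on the span of $\tau$. The sheaf consists of graded
$A$-modules $\cL(\tau)$ and compatible restriction maps
$\cL(\tau)\to\cL(\rho)$ for $\rho\subset\tau$. Let $\cL(\partial\tau)$ be
the module of compatible families of elements over the proper faces of
$\tau$, and let $M(\tau)$ be the kernel of $\cL(\tau)\to\cL(\partial\tau)$.
We need three properties:
\begin{itemize}
\item[(i)] $\cL(\tau)$ is a finitely generated free $A_\tau$-module. It
vanishes in negative degrees. In degree zero it equals $\R$, and there the
restriction maps are the identity.
\item[(ii)] The map $\cL(\tau)\to\cL(\partial\tau)$ is surjective.
\item[(iii)] $M(\sigma)$ vanishes in degrees $\le r/2$.
\end{itemize}
The first two come from the construction of $\cL$. The third is a
consequence of Karu's hard Lefschetz theorem [10]; see [5, Theorem 2.6].

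\begin{proof}[Proof of Proposition 1.1]
Consider the cellular complex $C^0\to C^1\to\cdots\to C^r$ of $\cL$, as in
[1] and [6]. Here $C^p$ is the direct sum of the $\cL(\tau)$ with $\tau$ of
codimension $p$, and the differentials are signed sums of restrictions. By
(ii) and induction on $\dim\tau$, there are isomorphisms of graded vector
spaces $\cL(\tau)\simeq\bigoplus_{\rho\subseteq\tau}M(\rho)$ which turn the
restrictions into projections. The summand of the complex belonging to
$\rho$ is $M(\rho)$ tensored with the augmented cellular chain complex of a
polytope with face lattice $[\rho,\sigma]$. It is acyclic unless
$\rho=\sigma$. Hence the modules of cocycles $Z^p$ fit into exact sequences
\begin{equation}
0\ \to\ Z^p\ \to\ C^p\ \to\ Z^{p+1}\ \to\ 0\qquad(0\le p\le r),
\end{equation}
with $Z^0=M(\sigma)$ and $Z^{r+1}=0$. Let $z_p$ be the dimension of $Z^p$ in
degree zero. Then
\begin{equation}
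N_p\ =\ z_p+z_{p+1}.
\end{equation}

By (i), the $A$-module $C^p$ has projective dimension $p$. Descending
induction in (1.2) shows that $Z^p$ has projective dimension at most $p$,
hence depth at least $r-p$. Since $\Tor^A_{p+1}(C^p,\R)=0$, we also get
degree preserving inclusions
$\Tor^A_{p+1}(Z^{p+1},\R)\hookrightarrow\Tor^A_p(Z^p,\R)$. So (iii) implies
\begin{equation}
\Tor^A_p(Z^p,\R)\ \hbox{ vanishes in degrees }\le r/2 .
\end{equation}

Now fix $p$ with $1\le p\le r/2$. Choose coordinates $x_1,\dots,x_r$ such
that $x_{p+1},\dots,x_r$ restrict to coordinates on the span of each face of
codimension $p$, and put $B=\R[x_{p+1},\dots,x_r]$. The module $Z=Z^p$ is
finitely generated over $B$, because $C^p$ is. It has depth at least $r-p$,
so it is free over $B$. Let $\bar Z=Z/(x_{p+1},\dots,x_r)Z$. The Koszul
complex identifies $\Tor_p^A(Z,\R)$ with the space of elements of $\bar Z$
killed by $x_1,\dots,x_p$, with degrees raised by $p$. By (1.4), no nonzero
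element of degree zero is killed by $x_1,\dots,x_p$. Thus
$z\mapsto(x_1z,\dots,x_pz)$ embeds $\bar Z_0$ in $(A_1\bar Z_0)^p$, and
$\dim A_1\bar Z_0\ge z_p/p$.

Lift bases of $\bar Z_0$ and $A_1\bar Z_0$ to homogeneous elements of
$A\cdot Z_0$. These lifts are part of a $B$-basis of $Z$, so they are
linearly independent over $B$. They lie in the $A$-submodule of $C^p$
generated in degree zero. By (i) this submodule is $\bigoplus_\tau A_\tau$,
which has rank $N_p$ over $B$. Therefore $z_p+z_p/p\le N_p$. By (1.3) this
says that $z_p\le p\,z_{p+1}$, and so
$N_p\le(p+1)z_{p+1}\le(p+1)N_{p+1}$.
\end{proof}

We apply this inequality to intervals in the face lattice and sum the
results, as is done with other inequalities in [9] and [11].

\begin{corollary}
Let $P$ be a polytope of rank $r\ge1$, and let $\alpha$ be a composition of
$r$ with $m$ parts. Then $P$ has a face $F$ with
$$ \rk F\ \ge\ \max\{r/m,\ \sqrt r\,\}\qquad\hbox{and}\qquad
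\varphi(F)\ \le\ r^{mr}\cdot\varphi(P)/f_\alpha(P). $$
\end{corollary}

\begin{proof}
Suppose that $\alpha_i\le\alpha_{i+1}$ and $\alpha_{i+1}>0$. Let $\alpha'$
be obtained by replacing these two parts by $\alpha_i+1$ and
$\alpha_{i+1}-1$. We claim that $f_\alpha(P)\le r\cdot f_{\alpha'}(P)$. This
is clear if $\alpha_i=0$. Otherwise fix all members of the chain (1.1) except
$G_i$, apply Proposition 1.1 to $G_{i+1}/G_{i-1}$ with $p=\alpha_i$, and
sum.

Each such replacement lowers $\sum_i i\alpha_i$ by one. After at most $mr$
replacements we reach a composition $\beta$ which admits no further one, and
$f_\alpha(P)\le r^{mr}f_\beta(P)$. The parts of $\beta$ are nonincreasing,
and its positive parts are distinct. Hence $\beta_1\ge r/m$ and
$\beta_1^2\ge r$. A chain counted by $f_\beta(P)$ lies in at least
$\varphi(G_1)$ flags, and each flag contains exactly one such chain. So one
of these chains has $\varphi(G_1)\le\varphi(P)/f_\beta(P)$, and we take
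$F=G_1$.
\end{proof}

\begin{corollary}
For $\ell\ge4$, every polytope of rank at least $\ell^2$ has a face $F$ of
rank $\ell$ with $\log\varphi(F)\le\ell^5$.
\end{corollary}

\begin{proof}
Pass to a face of rank $r=\ell^2$ and take $\alpha=(1,\dots,1)$, so that
$f_\alpha=\varphi$. Corollary 1.2 gives a face of rank at least $\ell$ with
$\log\varphi\le2\ell^4\log\ell\le\ell^5$. Let $F$ be any of its faces of
rank $\ell$.
\end{proof}

\section{Cutting flags into simplices}

Corollary 1.2 is strongest when $\alpha$ has few parts and $f_\alpha(P)$ is
close to $\varphi(P)$. For a simple polytope two parts suffice, since
$\varphi(P)=(r-1)!\,f_{(1,r-1)}(P)$. B\'ar\'any asked whether $\varphi(P)$
is always bounded by the number of faces times a function of $r$. Bondarenko
and Poliakova [4] proved such a bound with a fixed power of the number of
faces. We need a bound with exponent one, and we obtain it by allowing a few
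more parts.

\begin{theorem}
Let $P$ be a polytope of rank $r\ge1$, and let $m\ge2$ be an integer with
$$ \log r\ \le\ m\qquad\hbox{and}\qquad\log\varphi(P)\ \le\ (3/2)^m . $$
Then there is a composition $\alpha$ of $r$ with $m$ parts such that
$\varphi(P)\le2^{80m^2r}f_\alpha(P)$.
\end{theorem}

The proof will show that this remains true if one counts only those chains
(1.1) for which $G_i/G_{i-1}$ is a simplex for all $i<m$. It rests on two
lemmas about rearranging a flag.

Let $\Phi=(F_0,\dots,F_r)$ be a flag of $P$, with $\rk F_t=t$. For $0<t<r$
there are exactly two faces strictly between $F_{t-1}$ and $F_{t+1}$. Let
$s_t\Phi$ be the flag in which $F_t$ is replaced by the other one. For
$1\le a\le b\le r$ put
$$ D_{a,b}\ =\ s_{b-1}\circ\cdots\circ s_{a+1}\circ s_a , $$
which is the identity if $a=b$. This is a permutation of the set of flags.
It changes only the faces of ranks $a,\dots,b-1$, and the change depends
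only on the faces of ranks $a-1,\dots,b$. The same holds for its inverse.
These successive exchanges are also used in the proof of [4, Proposition C],
where the next lemma appears in a slightly different form.

\begin{lemma}
If $D_{a,b}\Phi=(G_0,\dots,G_r)$, then $F_a\vee G_{b-1}=F_b$.
\end{lemma}

\begin{proof}
This is clear for $b=a$. For $b>a$, the flag $D_{a,b-1}\Phi$ has the faces
$G_{b-2},F_{b-1},F_b$ in ranks $b-2,b-1,b$, and $F_a\vee G_{b-2}=F_{b-1}$ by
induction. Hence $F_a\vee G_{b-1}$ contains $F_{b-1}$ and $G_{b-1}$. These
are distinct facets of $F_b$.
\end{proof}

In a simplex, joining a vertex to a face raises the rank by at most one. The
following lemma says that in any other polytope a jump by two can be found
close to every flag.

\begin{lemma}
Let $\Phi$ be a flag such that $F_q/F_p$ is not a simplex. Then there are
integers $a,b$ with $p<a<b\le q$ such that the flags
$$ \Phi'\ =\ D_{p+1,b}^{-1}\,\Phi\qquad\hbox{and}\qquad
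\Phi''\ =\ D_{b-1,q-1}\,D_{b,q}\,D_{a,b-1}\,\Phi $$
satisfy $F'_{p+1}\vee F''_{q-2}=F_q$. Both flags agree with $\Phi$ in all
ranks $\le p$ and $\ge q$.
\end{lemma}

\begin{proof}
Let $b>p$ be least such that $Q=F_b/F_p$ is not a simplex. Then
$p+3\le b\le q$, and $T=F_{b-1}/F_p$ is a facet of $Q$ which is a simplex.
Put $v=F'_{p+1}$. Lemma 2.2, applied to $\Phi'$, gives
$v\vee F_{b-1}=F_b$. So $v$ is a vertex of $Q$ outside $T$.

Some facet of $T$ lies in no proper face of $Q$ together with $v$. Indeed,
otherwise every facet hyperplane of the simplex $\mathrm{conv}(T\cup\{v\})$
would support $Q$, and $Q$ would equal this simplex. Thus there is a face
$E$ of rank $b-2$ with
$$ F_p\subset E\subset F_{b-1}\qquad\hbox{and}\qquad E\vee v=F_b . $$
The flag $\Phi$ orders the vertices of $T$, and each $s_t$ with $p<t<b-1$
transposes two consecutive ones. Hence $D_{a,b-1}$ moves the vertex added in
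rank $a$ to the last place. Choose $a$ so that this is the vertex opposite
to $E$. Then $D_{a,b-1}\Phi$ has the faces $E,F_{b-1},F_b$ in ranks
$b-2,b-1,b$.

Let $G$ be the face of rank $q-1$ in $D_{b,q}D_{a,b-1}\Phi$. This flag still
has $E$ and $F_{b-1}$ in ranks $b-2$ and $b-1$. Two applications of Lemma
2.2 give
$$ F_b\vee G=F_q\qquad\hbox{and}\qquad F_{b-1}\vee F''_{q-2}=G . $$
Moreover $E=F''_{b-2}\subseteq F''_{q-2}$. Therefore $v\vee F''_{q-2}$
contains $F_b$, hence $G$, hence $F_q$. It is also contained in $F_q$. The
last assertion holds because only exchanges $s_t$ with $p<t<q$ were used.
\end{proof}

We write $H$ for Shannon entropy, in bits, and $\Phi_t$ for the initial
segment $(F_0,\dots,F_t)$ of a flag. The idea is to place the cuts so that,
between two consecutive cuts, all steps of a random flag carry the same
entropy up to a factor $3/2$. A jump by two would allow two steps to be
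described for the price of one, and this is impossible because $3/2<2$.

\begin{proof}[Proof of Theorem 2.1]
Put $L=\log\varphi(P)$, $K=16m$, and
$$ \varepsilon_i\ =\ \tfrac13\,(2/3)^{m-i}\qquad(0\le i\le m). $$
Then $\varepsilon_1+\dots+\varepsilon_m<1$ and $\varepsilon_0L\le1/3$. A
\emph{state} consists of a random flag $\Phi$, with an arbitrary
distribution, and a nonrandom sequence of integers
$0=t_0\le t_1\le\dots\le t_m=r$. Its \emph{value} is
\begin{equation}
J\ =\ \sum_{i=1}^m\bigl(\varepsilon_i\,H(\Phi_{t_i})-K\,t_i\bigr).
\end{equation}
By compactness the value attains a maximum $J^*$.

We begin with a lower bound for $J^*$. Let $\Phi$ be uniformly distributed,
and put $c_t=H(F_t\mid\Phi_{t-1})$, so that $c_1+\dots+c_r=L$. For $0<t<r$
the flag $s_t\Phi$ is uniform as well, and its face $G$ of rank $t$
satisfies $F_{t+1}=F_t\vee G$. Hence
$$ c_{t+1}\ \le\ H(G\mid\Phi_t)\ \le\ H(G\mid\Phi_{t-1})\ =\ c_t . $$
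For $0<i<m$ let $t_i$ be the number of indices $t$ with
$\varepsilon_ic_t>K$. These numbers are nondecreasing, so they define a
state. Since the $c_t$ are nonincreasing, we have
$$ \varepsilon_i\bigl(L-H(\Phi_{t_i})\bigr)\ =\ \sum_{t>t_i}\varepsilon_ic_t
\ \le\ K(r-t_i)\qquad(1\le i\le m). $$
Summing over $i$ gives
\begin{equation}
J^*\ \ge\ \sum_{i=1}^m\varepsilon_iL\ -\ Kmr .
\end{equation}

Next take a state of value $J^*$, and let $\pi$ be the random set of indices
$i$ for which $F_{t_i}/F_{t_{i-1}}$ is a simplex. It takes at most $2^m$
values, so $H(\Phi_t\mid\pi)\ge H(\Phi_t)-m$ for all $t$. Conditioning on a
suitable value of $\pi$, we obtain a state in which $\pi$ is constant and
whose value satisfies
\begin{equation}
J\ \ge\ J^*-m .
\end{equation}
For the rest of the proof, $\Phi$, $t_i$ and $J$ refer to this state. We
claim that $\pi$ contains $1,\dots,m-1$.

Suppose that $1\le i<m$ and $i\notin\pi$. Put $p=t_{i-1}$ and $q=t_i$, so
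that $q\ge p+3$. For every flag in the support of $\Phi$ fix a pair $(a,b)$
as in Lemma 2.3. This defines random flags $\Phi'$ and $\Phi''$ and a random
face $v=F'_{p+1}$, all of which are functions of $\Phi$. Let
$$ h\ =\ H(v\mid\Phi_p). $$
For $t\le p$ we have $\Phi'_t=\Phi''_t=\Phi_t$. For $t\ge q$ we can recover
$\Phi_t$ from $\Phi'_t$ and $b$, and also from $\Phi''_t$, $a$ and $b$. Each
of $a$ and $b$ has entropy at most $\log r\le m$. Therefore
\begin{equation}
H(\Phi'_t)\ \ge\ H(\Phi_t)-m\quad\hbox{and}\quad
H(\Phi''_t)\ \ge\ H(\Phi_t)-2m\qquad\hbox{for }t\ge q .
\end{equation}

If $i\ge2$, form the state with random flag $\Phi'$ in which $t_{i-1}$ is
raised from $p$ to $p+1$ and the other $t_j$ are unchanged. We have
$H(\Phi'_{p+1})=H(\Phi_p)+h$. By (2.4), the value of this state is at least
$J+\varepsilon_{i-1}h-K-m$. By (2.3), it is at most $J+m$. Hence
$\varepsilon_{i-1}h\le K+2m=18m$. The same inequality holds if $i=1$, because
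$h\le L$ and $\varepsilon_0L\le1/3$. In either case
\begin{equation}
\varepsilon_i\,h\ =\ \tfrac32\,\varepsilon_{i-1}h\ \le\ 27m .
\end{equation}

Now form the state with random flag $\Phi''$ in which $t_i$ is lowered from
$q$ to $q-2$ and the other $t_j$ are unchanged. By Lemma 2.3, the face
$F''_q=F_q$ is determined by $F''_{q-2}$ and $v$. After that there are two
choices for $F''_{q-1}$. Since $\Phi_p$ is a part of $\Phi''_{q-2}$, it
follows that
$$ H(\Phi''_q)\ \le\ H(\Phi''_{q-2})+h+1 . $$
Using (2.4) and (2.5), we see that the value of this state is at least
$$ J+2K-2m-\varepsilon_i(h+1)\ \ge\ J+3m-1\ >\ J+m . $$
This contradicts (2.3), and the claim is proved.

Finally, (2.1), (2.2) and (2.3) give
$$ \sum_{i=1}^m\varepsilon_i\bigl(L-H(\Phi_{t_i})\bigr)
\ \le\ Kmr+m-K\sum_{i=1}^mt_i\ \le\ Kmr\ =\ 16m^2r . $$
All terms on the left are nonnegative, and $\varepsilon_{m-1}=2/9$. So
$H(\Phi_{t_{m-1}})\ge L-72m^2r$. Let $\alpha_i=t_i-t_{i-1}$. There are at
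most $f_\alpha(P)$ possibilities for the chain
$F_{t_1},\dots,F_{t_{m-1}}$. By the claim, each chain which occurs can be
filled in to a segment $\Phi_{t_{m-1}}$ in
$\alpha_1!\cdots\alpha_{m-1}!\le r^r$ ways. Hence
$$ L-72m^2r\ \le\ H(\Phi_{t_{m-1}})\ \le\ \log f_\alpha(P)+mr , $$
which implies the asserted inequality.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem 2.1, the polytope $P$ has a face $F$ with
$\rk F\ge r/m$ and $\log\varphi(F)\le81m^2r$.
\end{corollary}

\begin{proof}
Apply Corollary 1.2 to the composition of Theorem 2.1, and use
$\log r\le m$.
\end{proof}

\section{Faces with few flags and few facets}

In this section faces are indexed by their dimension. We show that a
$d$-polytope with $2^{o(d^2/k)}$ flags already has $k$-faces of the required
size. The input is the upper bound theorem for flags of Bayer and Billera
[2, \S7]; see also [3, Corollary 6.6]. It states that a $j$-polytope with
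$N$ vertices has at most as many flags as the cyclic $j$-polytope with $N$
vertices.

\begin{lemma}
A polytope of dimension $j\ge2$ with $N$ facets has at most
$j!\,(2eN/j)^{j/2}$ flags.
\end{lemma}

\begin{proof}
Apply the upper bound theorem to the polar polytope, which has the same
number of flags. Each facet of the cyclic polytope lies in $j!$ flags. With
$u=\lfloor j/2\rfloor$, the number of these facets is
$$ \binom{N-\lceil j/2\rceil}{u}+\binom{N-u-1}{\lceil j/2\rceil-1}
\ \le\ \frac{2N^u}{u!}\ \le\ \Bigl(\frac{eN}{u}\Bigr)^u , $$
since $u!\ge e\,(u/e)^u$. The function $(eN/x)^x$ is increasing for
$0<x\le N$, so we may replace $u$ by $j/2$.
\end{proof}

Given a polytope of dimension $d$, let $\varphi_j$ be the least number of
flags in one of its $j$-faces. Define real numbers $\gamma_j$ by
\begin{equation}
\varphi_j\ =\ 2^{\gamma_j}\,(2e)^j\,j!\,.
\end{equation}

\begin{proposition}
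The sequence $\gamma_j/\bigl(j(j-1)\bigr)$ is nondecreasing for
$2\le j\le d$.
\end{proposition}

\begin{proof}
Let $3\le j\le d$. Choose a $j$-face with $\varphi_j$ flags, and let $N$ be
its number of facets. Lemma 3.1 and (3.1) give
$N\ge2ej\cdot2^{2\gamma_j/j}$. Counting flags according to their facet gives
$\varphi_j\ge N\varphi_{j-1}$. Together these say that
$\gamma_j\ge\gamma_{j-1}+2\gamma_j/j$, that is,
$(j-2)\gamma_j\ge j\gamma_{j-1}$. Divide by $j(j-1)(j-2)$.
\end{proof}

\begin{theorem}
Let $k\ge2$. Let $P$ be a polytope of rank $r$, and let $m\ge2$ be an
integer such that
$$ \log r\le m,\qquad\log\varphi(P)\le(3/2)^m,\qquad r\ge10^4\,k\,m^4 . $$
Then $P$ has
\begin{itemize}
\item[\rm(a)] a $k$-face with at most $6^k\,k!$ flags and at most $6^k$ vertices;
\item[\rm(b)] a $k$-face with fewer than $25k$ facets and fewer than $12^k$ vertices.
\end{itemize}
\end{theorem}

\begin{proof}
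Let $F$ be the face given by Corollary 2.4. Its dimension $d$ satisfies
$d\ge r/m-1\ge r/(2m)\ge4k$. Form the numbers $\varphi_j$ and $\gamma_j$ for
the polytope $F$. Then $\gamma_d\le\log\varphi(F)\le81m^2r$. For
$2\le j\le4k$, Proposition 3.2 gives
\begin{equation}
\gamma_j\ \le\ \frac{j^2}{d^2}\cdot81m^2r\ \le\ \frac{324\,j^2m^4}{r}
\ \le\ 0.13\,j .
\end{equation}
Since $2e\cdot2^{0.13}<6$, we conclude that
\begin{equation}
\varphi_j\ \le\ 6^j\,j!\qquad\hbox{for}\quad2\le j\le4k .
\end{equation}
Each vertex of a $k$-polytope lies in at least $k!$ flags, because its
vertex figure has rank $k$. So the case $j=k$ of (3.3) proves (a).

For (b), suppose that every $k$-face of $F$ has at least $25k$ facets. A
polytope has more facets than any one of its facets has. Hence every
$(k+i)$-face of $F$ has at least $25k+i$ facets, and
$\varphi_{k+i}\ge(25k+i)\,\varphi_{k+i-1}$. Starting from
$\varphi_{k-1}\ge(k-1)!$, we obtain
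$$ \ln\frac{\varphi_{4k}}{(4k)!}\ \ge\ \sum_{i=0}^{3k}\ln\frac{25k+i}{k+i}
\ \ge\ k\int_0^3\ln\frac{25+x}{1+x}\,dx , $$
because the integrand is positive and decreasing. The integral equals
$28\ln28-25\ln25-4\ln4$, which exceeds $7.28$. Since $4\ln6<7.17$, this
contradicts (3.3) for $j=4k$. So some $k$-face has fewer than $25k$ facets.
By Lemma 3.1 it has at most $(50e)^{k/2}\,k!<12^k\,k!$ flags, and hence
fewer than $12^k$ vertices.
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
Let $\ell\ge4$ be the least integer with $\ell\ge10^8\,k\,(\log\ell)^4$.
Then $\ell=O(k\log^4k)$. By Corollary 1.3, every polytope of dimension at
least $\ell^2-1$ has a face $P$ of rank $\ell$ with
$\log\varphi(P)\le\ell^5$. Put $m=\lceil9\log\ell\rceil$. Then
$(3/2)^m\ge\ell^5$, because $(3/2)^9>2^5$. Also $m\le10\log\ell$, so
$\ell\ge10^4km^4$. Thus Theorem 3.3 applies to $P$ with $r=\ell$.
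\end{proof}

The square of $k$ in the dimension comes only from Corollary 1.3. That step
can be omitted when the size of the polytope is known.

\begin{corollary}
There is an absolute constant $C'$ such that, for $k\ge2$ and $n\ge4$, the
conclusions of Theorem 3.3 hold for every polytope of dimension at least
$C'k\,(\log k+\log\log n)^4$ which has at most $n$ vertices or at most $n$
facets.
\end{corollary}

\begin{proof}
Choose an integer $m\ge2$ with $m=O(\log k+\log\log n)$ and
$(3/2)^m\ge10^4km^4\log n$. Put $r=10^4km^4$; then $\log r\le m$. If $C'$ is
large enough, the polytope has a face $P$ of rank $r$. This face has at most
$n$ vertices or at most $n$ facets, so $\varphi(P)\le n^r$. Hence Theorem
3.3 applies to $P$.
\end{proof}

\begin{example}
Suppose that all vertices of a polytope lie in $\{0,1\}^N$. A face of rank
$r$ then has fewer than $2^r$ vertices, since some $r-1$ of the coordinates
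are injective on it. Applying Corollary 3.4 to such a face, we see that
dimension $O(k\log^4k)$ suffices for these polytopes.

In the other direction, the factor $k$ in Corollary 3.4 is needed. In the
cyclic polytope of dimension $2k-2$ with $n$ vertices, any $k-1$ vertices
form a face. Hence every $k$-face of its polar has exactly $n-k+2$ facets.
For $n=26k$ this violates conclusion (b).
\end{example}

We end with a remark on the constants. Fix $k$ and let $\ell$ tend to
infinity in the proof of the main theorem. The bound $324\,k^2m^4/r$ for
$\gamma_k$ in (3.2) then tends to zero. Since $\varphi_k$ is an integer,
every polytope of sufficiently high dimension has a $k$-face with at most
$(2e)^k\,k!$ flags. Altogether,
$$ 2^k\ \le\ v(k)\ \le\ (2e)^k\qquad\hbox{and}\qquad 2k\ \le\ n(k)\ <\ 25k . $$
The constants of Sections 1 and 2 affect only the dimension from which these
bounds hold. The constant $2e$ comes from Lemma 3.1 alone. The upper bound
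theorem is far from sharp for cubes, so Proposition 3.2 would have to be
replaced by a different argument in order to reach $v(k)=2^k$ and $n(k)=2k$.

\section*{References}

\begin{enumerate}
\renewcommand{\labelenumi}{[\theenumi]}
\setlength{\itemsep}{1pt}

\item G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler and L.~Kaup:
``Combinatorial intersection cohomology for fans'',
\textsl{T\^ohoku Math.\ J.} \textbf{54} (2002) 1--41.

\item M.M.~Bayer and L.J.~Billera: ``Counting faces and chains in polytopes
and posets'', in \textsl{Combinatorics and Algebra}, Contemp.\ Math.\
\textbf{34}, 1984, pp.~207--252.

\item L.J.~Billera and R.~Ehrenborg: ``Monotonicity of the cd-index for
polytopes'', \textsl{Math.\ Z.} \textbf{233} (2000) 421--441.

\item A.~Bondarenko and D.~Poliakova: ``Flags, faces and Kalai's $3^d$
conjecture'', preprint, arXiv:2612.40105.

\item T.~Braden: ``Remarks on the combinatorial intersection cohomology of
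fans'', \textsl{Pure Appl.\ Math.\ Q.} \textbf{2} (2006) 1149--1186;
arXiv:math/0511488.

\item P.~Bressler and V.A.~Lunts: ``Intersection cohomology on nonrational
polytopes'', \textsl{Compositio Math.} \textbf{135} (2003) 245--278.

\item J.A.~De Loera, E.X.~Fang, S.~Guo, J.~Lu and H.~Zheng: ``On unavoidable
faces of high-dimensional polytopes'', preprint, arXiv:2609.00397.

\item J.~Hinman: ``A positive answer to B\'ar\'any's question on face
numbers of polytopes'', \textsl{Combinatorica} \textbf{43} (2023) 953--962.

\item G.~Kalai: ``On low-dimensional faces that high-dimensional polytopes
must have'', \textsl{Combinatorica} \textbf{10} (1990) 271--280.

\item K.~Karu: ``Hard Lefschetz theorem for nonrational polytopes'',
\textsl{Inventiones math.} \textbf{157} (2004) 419--447.

\item G.~Meisinger, P.~Kleinschmidt and G.~Kalai: ``Three theorems, with
computer-aided proofs, on three-dimensional faces and quotients of
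polytopes'', \textsl{Discrete Comput.\ Geom.} \textbf{24} (2000) 413--420.

\item V.V.~Nikulin: ``On the classification of arithmetic groups generated
by reflections in Lobachevsky spaces'', \textsl{Math.\ USSR Izv.}
\textbf{18} (1982) 99--123.

\end{enumerate}

\end{document}
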